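# The ultraviolet limit of non-relativistic QED: enhanced binding and a rigid classical charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ultraviolet limit of binding energies in the spinless Pauli–Fierz model, for every choice of bare mass and without dipole approximation or perturbation theory. The electron becomes a rigid, immobile classical charge with an explicit profile. Any fixed number of distinguishable particles merge into one such charge. We obtain the sharp asymptotics of the hydrogen binding energy, and with it the solution of the renormalization condition proposed by Lieb and Loss. We also prove that arbitrarily weak potentials bind at large cutoff or large charge, that two fermions bind through the radiation field, and that the effective mass is finite at every coupling.

## 1. Introduction

Hiroshima and Sasaki [HSa] showed that $N$ particles coupled to a scalar field can be trapped by a potential too weak to trap them without the field. Their picture is that the particles and their cloud behave as one heavy body. Their proof works in a scaling regime where the field reduces to a pair potential. We establish this picture for particles minimally coupled to the quantized Maxwell field, and identify the body.

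### The model

Set $\hbar=c=1$. Let $\mathsf P$ be the projection in $L^2(\mathbb R^3;\mathbb R^3)$ onto divergence-free fields with momenta $|k|\le\Lambda$. On the Fock space over its complexified range put $\omega=|k|$, $H_f=d\Gamma(\omega)$, $P_f=d\Gamma(k)$, and
$$A(f)=\tfrac1{\sqrt2}(a^*+a)(\omega^{-1/2}\mathsf Pf),\qquad \Pi(f)=\tfrac i{\sqrt2}(a^*-a)(\omega^{1/2}\mathsf Pf).$$
Then $[A(f),\Pi(g)]=i(f,\mathsf Pg)$. Taking point masses for $f$ defines $A(y)$, $\Pi(y)$ and $B=\operatorname{curl}A$. For $N$ spinless particles of charge $e>0$ and bare mass $m>0$,
$$H=\frac1{2m}\sum_{i=1}^N(p_i-eA(x_i))^2+\sum_{i<j}\frac{e^2}{4\pi|x_i-x_j|}+H_f .$$
As in [HSa], no permutation symmetry is imposed unless stated. Put $H^V=H+\sum_iV(x_i)$, $E=\inf\sigma(H)$ and $E^V=\inf\sigma(H^V)$. A *state* $\Phi$ is a unit vector in the form domain. We write $n_\Phi$ for its one-particle density, normalized to have integral one.

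### Best previous results

*Enhanced binding.* Hiroshima and Spohn [HS1] proved that weak potentials bind at large charge in the dipole approximation. In the full model, the binding threshold is known to decrease at small coupling [HVV, CVV], and by some positive amount at every coupling [KM]. For one particle in a scalar field see [BSS].

*Binding energies.* For $N=1$ and $V=-Z/|x|$ one has $E-E^V\ge mZ^2/2$ [GLL]. Lieb and Loss [LL2] proved an upper bound of order $m^{1/7}\Lambda^{6/7}$. They proposed to renormalize the mass by keeping this binding energy fixed. To my knowledge, no lower bound diverging with $\Lambda$ was known at fixed charge.

*Self-energy and effective mass.* Following [LL1, BH], Futakuchi [F1] proved the sharp asymptotics $E\sim c\,m^{-5/7}\Lambda^{12/7}$ for $N=1$. In [F2] he proved $m_{\rm eff}/m\ge(\Lambda/m)^{8/7-\epsilon}$, which excludes the renormalization at fixed effective mass considered in [HS2]. These papers do not treat external potentials. The paper [F2] leaves open the binding-energy scheme, upper bounds on $m_{\rm eff}$, and even the finiteness of $m_{\rm eff}$ at general coupling.

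### Results

Let $\xi=4.493\ldots$ be the first positive root of $\tan\xi=\xi$. Put $\mu=(10\pi\xi^3/3)^{1/7}$, $r_0=\xi/\mu$, and
$$\phi_0(x)=\mu^{-2}\Big(1-\frac{\sin\mu|x|}{\mu|x|\cos\xi}\Big)\mathbf 1_{|x|\le r_0},\qquad \rho=\phi_0^2,\qquad \rho_\ell=\ell^{-3}\rho(\cdot/\ell),$$
where
$$\ell=\Big(\frac{36\pi^4N}{e^2\,m\,\Lambda^6}\Big)^{1/7}.$$
The function $\rho$ is a probability density, positive on the open ball of radius $r_0$.

**Theorem 1 (ultraviolet limit).** *Fix $e$ and $N$. Let $\Lambda\to\infty$ with an arbitrary bare mass $m=m(\Lambda)>0$. If $N\ge2$, assume $\Lambda/m\to\infty$. Let $V$ and $g$ be real, bounded and uniformly continuous, and let $\Phi=\Phi_\Lambda$ be states with $\langle H-E\rangle_\Phi$ bounded.*

*(a) (Energy.) $\;E^V-E-N\inf_y(V*\rho_\ell)(y)\to0$.*

*(b) (Dynamics.) If $\Phi(t)=e^{-itH^V}\Phi$, then $\int g\,(n_{\Phi(t)}-n_\Phi)\to0$, locally uniformly in $t$.*

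*(c) (Shape.) If $\Lambda/m\to\infty$, there are probability measures $\nu_\Lambda$ with $\|n_\Phi-\rho_\ell*\nu_\Lambda\|_1\to0$.*

The limit is an immobile point charge if $m\Lambda^6\to\infty$. It is an immobile rigid ball if $m\Lambda^6$ has a finite positive limit, and an infinitely dilute charge if $m\Lambda^6\to0$. No choice of bare mass produces a particle that moves at bounded energy.

**Theorem 2 (atoms).** *Fix $e$, $N$ and $Z>0$, and let $V=-Z/|x|$. As $\Lambda/m\to\infty$,*
$$E-E^V=(1+o(1))\,\frac{Nc_0Z}{\ell},\qquad c_0=\int\frac{\rho(x)}{|x|}\,dx\approx1.76 .$$
*In particular, for $N=1$ the binding energy tends to $E_b\in(0,\infty)$ as $\Lambda\to\infty$ if and only if*
$$m\Lambda^6\to36\pi^4e^{-2}\big(E_b/(c_0Z)\big)^7 .$$

So the Lieb–Loss upper bound has the right order. Their scheme, however, yields binding energies linear in $Z$, so it cannot reproduce the hydrogenic $Z^2$ law for two different nuclei.

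**Theorem 3 (enhanced binding).**

*(a) Let $N=1$, and let $V$ be continuous, vanish at infinity, and be negative somewhere. Then $E^V-E\to\inf V$, both as $\Lambda\to\infty$ at fixed $e,m$ and as $e\to\infty$ at fixed $\Lambda,m$. In either limit $H^V$ eventually has a ground state.*

*(b) Let $E_1$ be the one-particle energy. Let $E_2^{F}$ be the two-particle energy on antisymmetric functions, with Coulomb repulsion and $V=0$. There is $c>0$ such that, for each $e$, $E_2^F\le(2-c)E_1$ when $\Lambda/m$ is large.*

Part (b) answers the question of [LL1] whether fermions bind through the radiation field.

For $N=1$, let $E(P)$ be the ground state energy at total momentum $P$, that is, of $\frac1{2m}(P-P_f-eA(0))^2+H_f$.

**Theorem 4 (effective mass).** *For all $e,m,\Lambda>0$ the following limit exists and equals the supremum:*
$$\frac1{2m_{\rm eff}}:=\lim_{P\to0}\frac{E(P)-E}{|P|^2}=\sup_{P\ne0}\frac{E(P)-E}{|P|^2}.$$
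*With $m_*=m+e^2\Lambda/(3\pi^2)$ one has $\;m\le m_{\rm eff}\le2(\sqrt E+\sqrt{m_*})^2$.*

At fixed $e$ this gives $m_{\rm eff}/m\le C(\Lambda/m)^{12/7}$ for large $\Lambda/m$. We do not determine the exact exponent, and we do not treat spin.

### Method and credit

In units of the cutoff the self-energy has order $L^5$, where $L=\Lambda\ell$, and it is known only up to $o(L^5)$. The binding energy has order $L^{-1}$. We must therefore localize the dressed particle, to a small fraction of its own radius, at cost $o(L^{-1})$.

We show that in every low-energy state the field fluctuations are suppressed on one ball, in which the particles have density $\rho$. We then localize the centre of this ball, as read off from the field. This avoids the large kinetic cost of localizing the particles themselves.

The Gaussian trial state and the use of the uncertainty principle come from [LL1], and the limiting functional from [BH]. A position estimator built from the field, controlled by an Agmon-type estimate, is used in [F2]. Our proofs use no result of [F1, F2], and recover the self-energy asymptotics of [F1] along the way.

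## 2. Preliminaries

By a dilation, $H$ is unitarily equivalent to $\Lambda$ times the same operator with cutoff $1$ and with $1/m$ replaced by $\lambda=\Lambda/m$. In Sections 2–6, $H$ and $E$ refer to this rescaled operator. Put
$$\kappa=\frac1{9\pi^2},\qquad L=\Lambda\ell,\qquad \Theta=\frac{N\lambda}{2L^2}.$$
The kernel of $\mathsf P$ satisfies $\mathsf P(y,y)=\kappa\,\mathrm{Id}$, and
$$N\lambda=(3e\kappa/2)^2L^7,\qquad\Theta\asymp L^5 .$$
Limits are taken as $L\to\infty$. Constants may depend on $e$ and $N$.

**Localization.** We use the Schrödinger representation. In it $A$ is a smooth Gaussian random field and $\langle H_f\rangle_\Phi=\frac12\|\nabla_A\Phi\|^2$, the gradient being taken with respect to the $L^2$ norm on $\operatorname{Ran}\mathsf P$. For a real Lipschitz function $g(x,A)$ put
$$\Gamma(g)=\tfrac\lambda2|\nabla_xg|^2+\tfrac12\|\nabla_Ag\|^2 .$$
For vector-valued $g$, sum over the components. For bounded $g$, the Leibniz rule gives
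$$\langle g\Phi,(H-E)g\Phi\rangle=\operatorname{Re}\langle g^2\Phi,(H-E)\Phi\rangle+\langle\Gamma(g)\rangle_\Phi. \tag{2.1}$$
The expectation of $H-E$ in $e^{itg}\Phi$ is a nonnegative quadratic polynomial in $t$. Hence
$$|\langle i[H,g]\rangle_\Phi|^2\le4\langle\Gamma(g)\rangle_\Phi\langle H-E\rangle_\Phi. \tag{2.2}$$

Let $S=(S_1,\dots,S_k)$ be Lipschitz and $\delta>0$. Fix a real $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\int\chi^2=1$. For $t\in\mathbb R^k$, multiply $\Phi$ by $\prod_i\delta^{-1/2}\chi((S_i-t_i)/\delta)$ and normalize. This gives states $\Phi_t$, supported where all $|S_i-t_i|\le\delta/2$, and a probability measure $\pi$ such that
$$|\Phi|^2=\int|\Phi_t|^2d\pi(t),\qquad \int\langle H\rangle_{\Phi_t}d\pi(t)=\langle H\rangle_\Phi+\|\chi'\|_2^2\,\delta^{-2}\langle\Gamma(S)\rangle_\Phi. \tag{2.3}$$

**Field bounds.** Let $\alpha_j(y)=a(\omega^{1/2}\mathsf P\delta_y\mathbf e_j)$. Then $H_f=\sum_j\int\alpha_j^*\alpha_j\,dy$ and $\frac12\Pi_j(y)^2\le\alpha_j^*\alpha_j+C$. Therefore, for bounded $\mathcal Q\subset\mathbb R^3$,
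$$H_f\ge\tfrac12\int_{\mathcal Q}|\Pi(y)|^2dy-C|\mathcal Q|. \tag{2.4}$$
We also use the standard bounds
$$|\partial^\gamma B(y)|^2+|\partial^\gamma\Pi(y)|^2\le C_\gamma(H_f+1). \tag{2.5}$$

**Lemma 1.** *Let $\mathcal E(\phi)=\|\nabla\phi\|_2^2+2\|\phi\|_1$. Its minimum over $\phi\ge0$ with $\|\phi\|_2=1$ is $\mathcal E_0=\mathcal E(\phi_0)$. Every minimizing sequence converges to $\phi_0$ in $H^1$ after translations.*

*Proof.* Minimizing over dilations gives a constant times $(\|\nabla\phi\|_2^2\|\phi\|_1^{4/3})^{3/7}$. Carlen and Loss [CL] proved that the optimizers of Nash's inequality $\|\phi\|_2^{10/3}\le C\|\nabla\phi\|_2^2\|\phi\|_1^{4/3}$ are exactly the multiples, dilates and translates of $\phi_0$. Direct integration gives $\|\phi_0\|_2=1$, $\|\nabla\phi_0\|_2^2=\frac35\mu^2$ and $\|\phi_0\|_1=\frac25\mu^2$. So $\phi_0$ has the optimal scale, and the minimizers are its translates.

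A minimizing sequence is bounded in $H^1\cap L^1$, so by Hölder's inequality its $L^3$ norm stays away from zero. After translations, a subsequence therefore converges weakly and a.e. to a function of mass $t\in(0,1]$. By scaling, the minimum at mass $t$ is $t^{5/7}\mathcal E_0$. The Brezis–Lieb lemma gives $1\ge t^{5/7}+(1-t)^{5/7}$, so $t=1$. The limit is then a minimizer, and the gradient norms converge. ∎

## 3. Trial states

**Lemma 2.** *Let $u$ be a real, normalized, compactly supported Lipschitz function on $\mathbb R^{3N}$, and let $u_L$ be its normalized dilation by any $L\asymp\lambda^{1/7}$. There are field states $\Psi$ with*
$$\langle H\rangle_{u_L\otimes\Psi}\le\frac\lambda{2L^2}\|\nabla u\|_2^2+\frac{3e\kappa}2\sqrt\lambda\,L^{3/2}\int\sqrt{Nn_u}+o(L^5).$$
*In particular, $u=\phi_0^{\otimes N}$ gives $E\le(\mathcal E_0+o(1))\Theta$.*

*Proof.* The terms $p\cdot A$ have zero expectation because $u$ is real, and the Coulomb term is $O(1/L)$. It remains to bound $H_f+\frac12\int w^2|A|^2$, where $w=e\sqrt{N\lambda\, n_{u_L}}$.

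Let $\sigma_j$ and $f_j$ be the singular values and right singular vectors of $w\mathsf P$. Then $\int w^2|A|^2=\sum_j\sigma_j^2A(f_j)^2$. Take $\Psi\propto\exp(-\frac12\sum_{j\le J}\sigma_jA(f_j)^2)$. In this state $A$ is Gaussian with covariance at most that of the vacuum, and $\langle A(f_j)^2\rangle\le1/(2\sigma_j)$ for $j\le J$. Also $\langle H_f\rangle=\frac12\sum_{j\le J}\sigma_j^2\langle A(f_j)^2\rangle$. Letting $J\to\infty$ gives
$$\inf\sigma\Big(H_f+\tfrac12\int w^2|A|^2\Big)\le\tfrac12\|w\mathsf P\|_{\rm tr}. \tag{3.1}$$

Choose a real Schwartz function $q$ with compactly supported Fourier transform, such that $q^2\ge\sqrt{Nn_u}$ and $\int q^2$ is arbitrarily close to $\int\sqrt{Nn_u}$. With $q_L=q(\cdot/L)$ we have $\|w\mathsf P\|_{\rm tr}\le e\sqrt\lambda L^{-3/2}\|q_L^2\mathsf P\|_{\rm tr}$. For $L\ge1$,
$$q_L^2\mathsf P=(q_L\mathsf P)(\mathsf Pq_L\mathsf P)+(q_L\mathbf 1_{|k|\le C})\big((1-\mathsf P)q_L\mathsf P\big).$$
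The first two factors have squared Hilbert–Schmidt norm at most $3\kappa L^3\int q^2$. That of the third is $O(L^3)$. That of the fourth is a constant times
$$L^3\iint|\hat q(p)|^2\,|(1-\mathsf P(k+p/L))\mathsf P(k)|^2\,dk\,dp=o(L^3),$$
by continuity of translations in $L^2$. Hence $\|q_L^2\mathsf P\|_{\rm tr}\le(3\kappa+o(1))L^3\int q^2$. ∎

## 4. A magnetic inequality

Fix the parameters
$$s=\log L,\qquad M=s^{1/2},\qquad T=s^{1/7},\qquad R=L^{1/4}.$$
Note that $M/s\to0$ and $T^3/M\to0$.

Let $\vartheta$ be a smooth radial probability density supported in the unit ball, with $\hat\vartheta(k)=\int e^{-ikx}\vartheta\ge0$. Put $\vartheta_t=t^{-3}\vartheta(\cdot/t)$. By Newton's theorem, $G=(-\Delta)^{-1}(\vartheta_{1/s}-\vartheta_s)$ is smooth and supported in $|x|\le s$. Also $|\nabla G|\le s^C$.

The operator $\mathcal Tv=\operatorname{curl}\operatorname{curl}(G*v)$ has symbol
$$(\hat\vartheta(k/s)-\hat\vartheta(sk))(1-k\otimes k/|k|^2),$$
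so $\|\mathcal T\|_{L^2\to L^2}\le1$. Define
$$b=eL\,\mathcal TA,\qquad\tau(b)=\frac b{\sqrt{1+|b|^2/M}},\qquad U=|\tau(b)|^2\le\min(|b|^2,M).$$
Thus $b$ is a local, gauge-invariant substitute for $eLA$. Put $D=\nabla-ieA$ and $\beta(x)=\sup_{|y-x|\le2s^2}|B(y)|$.

**Lemma 3.** *Uniformly in smooth $A$, in cubes $Q$ of side $s^2$, and in $u\in H^1(Q)$,*
$$\int_Q\big(|\nabla|u||^2+L^{-2}U|u|^2\big)\le(1+o(1))\int_Q|Du|^2+\int_Q\big(o(L^{-2})+L^{-11}\beta^2\big)|u|^2 .$$

*Proof.* We may take $u$ smooth with $\int_Q|u|^2=|Q|=s^6$. Put $r=|u|$ and $\mathcal K=\int_Q|Du|^2$. Where $r>0$, put $v=r^{-2}\operatorname{Im}(\bar uDu)$. There we have
$$|Du|^2=|\nabla r|^2+r^2|v|^2,\qquad\operatorname{curl}v=-eB .$$
If $\mathcal K\ge s^7L^{-2}$, then $L^{-2}\int_Q Ur^2\le(M/s)\mathcal K$, and we are done.

Otherwise the Poincaré–Sobolev inequality gives $\|r-1\|_{L^6(Q)}\le C\mathcal K^{1/2}\le s^C/L$. Let $h\in[0,1]$ be a smooth function of $r$ with slope at most $2s$, equal to $0$ for $r\le1-2/s$ and to $1$ for $r\ge1-1/s$. Then
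$$\int_Q|hv|^2\le(1+o(1))\int_Qr^2|v|^2,\qquad\int_Q|\nabla h\times v|\le Cs\mathcal K,\qquad|\{h\ne1\}|\le s^CL^{-6}.$$
On all of $Q$, including the zeros of $u$,
$$eB=-\operatorname{curl}(hv)+\nabla h\times v+e(1-h)B .$$
Apply $\operatorname{curl}(G*\cdot)$. On $Q'=\{x\in Q:\operatorname{dist}(x,\partial Q)>s\}$ this gives
$$|L^{-1}b+\mathcal T(\mathbf 1_Qhv)|\le s^C\big(L^{-2}+L^{-6}\sup\nolimits_Q|B|\big).$$
Since $\|\mathcal T\|\le1$,
$$L^{-2}\int_{Q'}|b|^2\le(1+o(1))\int_Qr^2|v|^2+s^C\big(L^{-4}+L^{-12}\sup\nolimits_Q|B|^2\big).$$
Finally,
$$\int_QUr^2\le\int_{Q'}|b|^2+M|Q\setminus Q'|+M\|r^2-1\|_{L^1(Q)},$$
and the last two terms are $o(|Q|)$. ∎

By (2.5) and the Sobolev embedding, $\beta(x)^2\le s^C(H_f+1)$. So $\lambda L^{-11}\beta^2\le o(1)(H_f+1)$.

**From now on lengths are measured in units of $L$.** This applies to the $x_i$, to $n_\Phi$, and to the arguments of $b$, $U$ and $\Pi$. The gradient $\nabla_A$ is unchanged, so
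$$\Gamma(g)=\tfrac\Theta N|\nabla_xg|^2+\tfrac12\|\nabla_Ag\|^2 .$$
Summing Lemma 3 over cubes and particles gives, for every state,
$$(1+o(1))\frac{\langle H\rangle}\Theta+o(1)\ge\frac1N\sum_i\Big(\|\nabla_i|\Phi|\|^2+\langle U(x_i)\rangle\Big)+\frac{\langle H_f\rangle}\Theta. \tag{4.1}$$

## 5. Rigidity of low-energy states

Let $\zeta(t)=\min(1,(2-t)_+)$, and fix $K\ge1$. Define
$$F(y)=\zeta(|b(y)|/K),\qquad f(y)=\frac1{|B_y|}\int_{B_y}F,$$
where $B_y$ is the ball of radius $r_0$ about $y$. The function $F$ marks the places where the field is very small. Let $f_0(y)=|B_y\cap B_0|/|B_0|$. Since $\|\mathcal T\|\le1$, the Cauchy–Schwarz inequality gives
$$\|\nabla_Af(y)\|\le C\,\frac LK\,L^{-3/2}=\frac C{K\sqrt L}. \tag{5.1}$$

Fix a grid of cubes of side $1/s$. Call a state *sharp* if there are points $t_1,\dots,t_N$ such that, on its support:

- $|x_i-t_i|\le T$ for all $i$;
- the averages of $U$ and of $F$ over each grid cube meeting $\mathcal Q=\bigcup_i\{|y-t_i|\le20R\}$ vary by at most $1/s$.

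Every state splits into sharp states as in (2.3), at mean energy cost $o(\Theta)$. Indeed, localizing the $x_i$ costs $C\Theta/T^2$. There then remain at most $Cs^3R^3$ averages to localize. Each has $\Gamma\le s^C/L$, as in (5.1), so together they cost at most $s^CR^3/L=o(1)$.

**Lemma 4.** *There are numbers $\delta(K)\to0$, as $K\to\infty$, with the following property. Let $\Phi$ be a sequence of sharp states with $\limsup\langle H\rangle_\Phi/\Theta\le\mathcal E_0$. Then $\langle H\rangle_\Phi/\Theta\to\mathcal E_0$. Moreover there are points $z$, with $|z-t_i|\le T+r_0$ for large $L$, such that $\|n_\Phi-\rho(\cdot-z)\|_1\to0$ and, throughout the support of $\Phi$,*
$$\sup_{|y|\le10R}|f(z+y)-f_0(y)|\le\delta(K)+o(1).$$

*Proof.* Put
$$\phi=\sqrt{n_\Phi},\qquad\bar U(y)=\langle U(y)\rangle,\qquad\bar F(y)=\langle F(y)\rangle,\qquad I(y)=\frac{\langle|\Pi(y)|^2\rangle}{(3e\kappa L/2)^2}.$$

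*Step 1: decoupling.* On the support of $\Phi$, the function $U-\bar U$ is bounded by $M$, and its cube averages are at most $1/s$ in modulus. For $r\in H^1$ supported in $\mathcal Q$, the $L^1$ Poincaré inequality on each cube gives
$$\Big|\int(U-\bar U)r^2\Big|\le\frac1s\int r^2+\frac{CM}s\int|\nabla(r^2)|\le o(1)\|r\|_{H^1}^2 .$$
We may therefore replace $U$ by $\bar U$ in (4.1). By Cauchy–Schwarz, $\|\nabla\phi\|_2^2\le N^{-1}\sum_i\|\nabla_i|\Phi|\|^2$. Now apply (2.4), whose error is $CL^3R^3=o(\Theta)$. We obtain
$$\frac{\langle H\rangle}\Theta+o(1)\ge\|\nabla\phi\|_2^2+\int_{\mathcal Q}(\bar U\phi^2+I). \tag{5.2}$$

*Step 2: uncertainty.* By rotation invariance and the formula for the symbol of $\mathcal T$,
$$[b_j(y),\Pi_k(y)]=ieL(\kappa+o(1))\delta_{jk}.$$
For a bounded smooth vector field $Y$ on $\mathbb R^3$ with bounded derivative, Cauchy–Schwarz then gives
$$\langle\operatorname{div}Y(b(y))\rangle\le(3+o(1))\,I(y)^{1/2}\langle|Y(b(y))|^2\rangle^{1/2}.$$

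First take $Y=\tau$. With $a=|b|^2/M$,
$$\operatorname{div}\tau=\frac{3+2a}{(1+a)^{3/2}}\ge\frac3{1+a}=3\Big(1-\frac UM\Big).$$
Hence $(1+o(1))I\ge1/\bar U-2/M$, and therefore
$$(1+o(1))(\bar U\phi^2+I)\ge2\phi-2/M. \tag{5.3}$$

Next take $Y=b/(K^2+|b|^2)$, for which $\operatorname{div}Y\ge(K^2+|b|^2)^{-1}\ge|Y|^2$. This gives $\langle(K^2+|b|^2)^{-1}\rangle\le CI$, and so
$$\bar F\le CK^2I. \tag{5.4}$$

*Step 3: the particles.* Integrate (5.3) over the support of $\phi$, whose volume is $O(T^3)=o(M)$. Then (5.2) gives $\langle H\rangle/\Theta+o(1)\ge\mathcal E(\phi)$. By Lemma 1, $\langle H\rangle/\Theta\to\mathcal E_0$, and $\phi(\cdot+z)\to\phi_0$ in $H^1$ for suitable $z$. Each $x_i$ lies in $B_z$ with probability tending to one, so $|z-t_i|\le T+r_0$.

*Step 4: the field.* Integrating (5.3) over $B_z$ alone gives
$$\|\nabla\phi\|_2^2+\int_{B_z}(\bar U\phi^2+I)\ge\mathcal E_0-o(1).$$
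By (5.2), $\int_{\mathcal Q\setminus B_z}I\to0$. By (5.4), $\int_{\mathcal Q\setminus B_z}\bar F\to0$.

Inside the ball we use $1-F\le2U/K^2$, valid once $M\ge K^2$. With (5.2) it gives $\int(1-\bar F)\rho(\cdot-z)\le C/K^2+o(1)$. Therefore
$$\|\bar F-\mathbf 1_{B_z}\|_{L^1(\mathcal Q)}\le|\{0<\rho<1/K\}|+C/K+o(1).$$
By sharpness, for $|y-z|\le10R$ the value $f(y)$ differs from the average of $\bar F$ over $B_y$ by $O(1/s)$. This proves the last assertion. ∎

Applying Lemma 4 to a sharp piece of an approximate ground state, and using Lemma 2, gives
$$E=(\mathcal E_0+o(1))\Theta. \tag{5.5}$$
For $N=1$ this is the fixed-charge asymptotics of [F1].

## 6. A collective coordinate

**Proposition 5.** *For each small $\eta>0$ and all large $L$ there is a Lipschitz function $X(x,A)\in\mathbb R^3$, covariant under joint translations of particles and field, with the following properties. The constants $C$ do not depend on $\eta$.*

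*(i) For states with $\langle H-E\rangle=o(\Theta)$, uniformly in bounded $W$,*
$$\Big|\int Wn_\Phi-\langle(W*\rho)(X)\rangle_\Phi\Big|\le(C\eta+o(1))\|W\|_\infty .$$

*(ii) Let $\mathcal V(x)$ be real with $|\mathcal V|\le1$. Every state in the spectral subspace $\{H+\mathcal V\le E+2\}$ satisfies $\langle\Gamma(X)\rangle\le\eta^3/L$.*

*(iii) For all $y_0\in\mathbb R^3$ and $d>0$, some state supported in $\{|X-y_0|\le d\}$ has $\langle H-E\rangle\le C\eta^3/(Ld^2)$.*

*Proof.* Choose $K$ with $\delta(K)<\eta$ and $K\ge\eta^{-2}$.

*Construction.* Put $w_0=(f_0-\frac12)_+$ and
$$w(y)=\zeta\Big(\frac{|y-x_1|}{3R}\Big)\big(f(y)-\tfrac12\big)_+,\qquad X=x_1+\frac{\int(y-x_1)w(y)\,dy}{\max(\int w,\frac12\int w_0)} .$$
Differentiating, and using (5.1), gives the crude bound
$$\Gamma(X)\le C\Theta R^6+CR^8/L\le L^7. \tag{6.1}$$
Define the defect
$$\mathcal D(x,A)=\inf_z\max\Big\{\frac{|z-x_1|}R,\ \frac1\eta\sup_{|y|\le10R}|f(z+y)-f_0(y)|\Big\}.$$
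Infima and suprema preserve Lipschitz constants, so $\Gamma(\mathcal D)\le2\Theta/R^2$ for large $L$.

Suppose $\mathcal D<2$, and let $z$ be any point at which the maximum is less than $2$. The window $|y-x_1|\le6R$ lies within distance $8R$ of $z$. In that window $f<2\eta<\frac12$, except where $|y-z|\le2r_0$. On this smaller ball the factor $\zeta$ equals $1$.

Hence $w$ is supported in $|y-z|\le2r_0$, is locally independent of $x$, and satisfies $|w-w_0(\cdot-z)|\le2\eta$. For small $\eta$ it follows that $X=\int yw/\int w$. Since $w_0$ is radial, (5.1) gives
$$|X-z|\le C\eta,\qquad\nabla_xX=0,\qquad\Gamma(X)\le\frac C{K^2L}\qquad\text{on }\{\mathcal D<2\}. \tag{6.2}$$

*Proof of (i).* Split $\Phi$ into sharp states. Their energies above $E$ are nonnegative and have mean $o(\Theta)$. By Markov's inequality, these energies are uniformly $o(\Theta)$ outside a set of $\pi$-measure $o(1)$. Lemma 4 holds for every sequence, so it applies uniformly to the remaining pieces.

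On the support of such a piece, $\mathcal D<1$, and $|X-z|\le C\eta$ with $z$ as in Lemma 4. Its density is within $o(1)$ of $\rho(\cdot-z)$ in $L^1$. Since $\|\rho(\cdot-X)-\rho(\cdot-z)\|_1\le C\eta$, averaging over the pieces proves (i).

The same argument shows that $\langle\mathbf 1_{\mathcal D\ge1}\rangle\to0$ whenever $\langle H-E\rangle=o(\Theta)$. Consequently there is $c_\eta>0$ such that, for large $L$,
$$\langle H-E\rangle\ge c_\eta\Theta\quad\text{for all states supported in }\{\mathcal D\ge1\}. \tag{6.3}$$

*Proof of (ii).* Let $\mathsf Q$ be the spectral projection in question. For $0\le j\le20$ put $a_j=\|\mathbf 1_{\mathcal D\ge1+j/20}\,\mathsf Q\|$. Let $g=\min(1,(20(\mathcal D-1)-j)_+)$, and let $\Phi=\mathsf Q\Phi$ be a state.

The vector $(H+\mathcal V-E)\Phi$ lies in $\operatorname{Ran}\mathsf Q$ and has norm at most $2$. By (6.3) and (2.1),
$$c_\eta\Theta\|g\Phi\|^2\le\operatorname{Re}\langle g\Phi,g(H+\mathcal V-E)\Phi\rangle+\|g\Phi\|^2+\langle\Gamma(g)\rangle\le(3+C\Theta R^{-2})\,a_j^2 .$$
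Thus $a_{j+1}^2\le C_\eta R^{-2}a_j^2$, and so $a_{20}^2=O_\eta(L^{-10})$. By (6.1) and (6.2),
$$\langle\Gamma(X)\rangle\le\frac{C\eta^4}L+O_\eta(L^{-3})\le\frac{\eta^3}L .$$

*Proof of (iii).* Take a state in an arbitrarily narrow spectral interval of $H$ at $E$. Apply (2.3) with $S=X$ and $\delta=d$, and use (ii) with $\mathcal V=0$. Select a piece whose energy is at most the mean, and translate it to $y_0$. ∎

## 7. Proofs of Theorems 1 and 2

In this section $\Delta=E^V-E$ is measured in the original units.

**Proof of Theorem 1.** By passing to subsequences, we may assume that $\Lambda/m$ is bounded or tends to infinity. We may also assume that $g$ is Lipschitz.

Suppose first that $\Lambda/m$ is bounded. Then $N=1$, $m\to\infty$ and $\ell\to0$. In the original units, localizing $x$ on a scale $\eta$ costs $C/(m\eta^2)\to0$, so $\Delta\to\inf V$. This is (a). By (2.2), $\int g\,n_{\Phi(t)}$ changes at rate $O(m^{-1/2})$, which gives (b).

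Now let $\Lambda/m\to\infty$. In the units of Section 6 the physical Hamiltonian is $\Lambda(H+\mathcal V)$, where
$$\mathcal V=\Lambda^{-1}\sum_iW(x_i),\qquad W=V(\ell\,\cdot).$$
Note that $\inf W*\rho=\inf V*\rho_\ell$.

(a) Approximate minimizers of $H+\mathcal V$ have $\langle H-E\rangle=O(1/\Lambda)$. Since $H\ge E$, Proposition 5(i) gives
$$\Delta\ge N\inf W*\rho-C\eta-o(1).$$
For the upper bound, use the state of Proposition 5(iii), with $y_0$ an approximate minimum point of $W*\rho$ and $d=\eta\max(1,\ell^{-1})$. Since $L=\Lambda\ell$, its physical energy above $E$ is at most
$$\frac{C\Lambda\eta^3}{Ld^2}=C\eta\min(\ell,\ell^{-1})\le C\eta .$$
Over a distance $d$, the function $W*\rho$ varies by at most $C\eta\|V\|_\infty$ if $\ell\ge1$. If $\ell\le1$, it varies by at most $\sup_{|y-y'|\le\eta}|V(y)-V(y')|$. Apply Proposition 5(i), let $\Lambda\to\infty$, and then let $\eta\to0$.

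(b) Replace $\Phi$ by its normalized projection onto $\{H+\mathcal V\le E+2\}$. This changes $\Phi(t)$ by $O(\Lambda^{-1/2})$ in norm. The new state satisfies $\langle H-E\rangle=O(1/\Lambda)$ at all times.

Put $\tilde g=g(\ell\,\cdot)*\rho$, so that $|\nabla\tilde g|\le C\min(1,\ell)$. By (2.2) and Proposition 5(ii), in physical time,
$$\Big|\frac d{dt}\langle\tilde g(X)\rangle\Big|\le C\Lambda\min(1,\ell)\Big(\frac{\eta^3}L\Big)^{1/2}\Lambda^{-1/2}\le C\eta^{3/2}.$$
By Proposition 5(i), $\langle\tilde g(X)\rangle$ is within $C\eta+o(1)$ of the expectation of $g$, uniformly in $t$. Let $\Lambda\to\infty$, and then $\eta\to0$.

(c) Take for $\nu_\Lambda$ the law of $\ell X$, apply Proposition 5(i), and let $\eta\to0$ sufficiently slowly. ∎

**Proof of Theorem 2.** The physical Hamiltonian is now $\Lambda\big(H-\frac ZL\sum_i|x_i|^{-1}\big)$. Put $W_\delta=\min(|x|^{-1},\delta^{-1})$. The state of Proposition 5(iii) with $y_0=0$ and $d=\eta$ gives
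$$-\ell\Delta\ge NZ\,(W_\delta*\rho)(0)-C_\delta\eta-o(1).$$

For the converse, note that $|x|^{-1}\le W_\delta+\delta|x|^{-2}$. Hardy's inequality and the diamagnetic inequality give $\sum_i|x_i|^{-2}\le4NH/\Theta$. It follows that approximate minimizers have $\langle H-E\rangle=O(1/L)$. Proposition 5(i) then yields
$$-\ell\Delta\le NZ\sup W_\delta*\rho+C\delta+C_\delta\eta+o(1).$$
By Newton's theorem, $\sup|\cdot|^{-1}*\rho=c_0$. Let $L\to\infty$, $\eta\to0$ and $\delta\to0$, in this order.

For the last assertion it remains to exclude sequences with $\Lambda/m$ bounded. Along these, $m\to\infty$, and the binding energy is at least $mZ^2/2\to\infty$ by [GLL]. ∎

## 8. Proofs of Theorems 3 and 4

We use here the representation in which the $\Pi(f)$ are multiplication operators on a Gaussian $L^2$ space (see [H]). In it:

- $e^{-tH_f}$ is a symmetric Markov semigroup, and $\langle H_f\rangle_\Phi=\frac12\|\omega\nabla_\Pi\Phi\|^2$;
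- $e^{it\cdot P_f}$ acts by translating the field configuration;
- $e^{-itA(f)}$ shifts $\Pi$ by $t\mathsf Pf$ and multiplies by the positive square root of the Radon–Nikodym derivative.

**Proof of Theorem 3(a).** The limit $\Lambda\to\infty$ is Theorem 1(a) with $\ell\to0$.

For $e\to\infty$, take $\Lambda=1$ with unscaled lengths. Constants are now independent of $e$. Taking $L=1$ in the proof of Lemma 2, (3.1) gives $E\le Ce$. Put
$$X=x-\frac{\Pi(x)}{e\kappa}.$$
Since $[A_j(x),\Pi_k(x)]=i\kappa\delta_{jk}$, the constant terms cancel in the commutator
$$[p_j-eA_j(x),X_k]=\frac i{e\kappa}\,\partial_j\Pi_k(x).$$
The operators $p_j-eA_j(x)$ are of first order in this representation. So (2.3) holds for $S=X$, with $\Gamma(X)$ replaced by
$$\Gamma'=(e\kappa)^{-2}\big(\tfrac1{2m}|\nabla\Pi(x)|^2+C\big).$$
By (2.5), approximate ground states satisfy $\langle\Gamma'\rangle+\langle|X-x|^2\rangle\le C/e$.

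Localize $X$ on a scale $\eta$, translate each piece to a given point $y_0$, and average. By Chebyshev's inequality,
$$\inf V\le E^V-E\le\sup_{|y-y_0|\le2\eta}V(y)+\frac C{e\eta^2}.$$
This proves the second limit.

In both limits $E^V<E$ eventually. For one particle and such $V$, this inequality implies the existence of a ground state at every coupling [GLL, Theorem 2.1]. ∎

**Proof of Theorem 3(b).** Let $\phi_\pm$ be the translates of $\phi_0$ centred at $\pm(r_0-\delta)\mathbf e_1$, and let $u$ be their normalized Slater determinant. Their supports overlap in a lens of volume $\asymp\delta^2$. Since $\phi_0$ vanishes exactly to second order at $|x|=r_0$,
$$S=\int\phi_+\phi_-=O(\delta^6),\qquad S'=\int\nabla\phi_+\!\cdot\nabla\phi_-=O(\delta^4),\qquad\int\min(\phi_+,\phi_-)\ge c\delta^4 .$$
Moreover
$$\|\nabla u\|_2^2=\frac{2\|\nabla\phi_0\|_2^2-2SS'}{1-S^2},\qquad2n_u\le\frac{\phi_+^2+\phi_-^2}{1-S^2}.$$
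Using $\sqrt{a^2+b^2}\le a+b-\frac12\min(a,b)$ for $a,b\ge0$, we get, for small $\delta$,
$$\|\nabla u\|_2^2+2\int\sqrt{2n_u}\le2\mathcal E_0-c\delta^4+O(\delta^{10})<2\mathcal E_0 .$$
Apply Lemma 2 to $u$ with the one-particle value of $L$, and compare with (5.5) for $N=1$. ∎

**Proof of Theorem 4.** We use the original units. Let $q_P$ be the form of the fibre Hamiltonian, with domain $D(H_f^{1/2})\cap D(|P_f|)$. Since $A(0)$ is $H_f^{1/2}$-bounded, this domain consists of the vectors in $D(H_f^{1/2})$ that lie in the domains of the three self-adjoint operators $P_{f,j}+eA_j(0)$.

The function $E(P)$ is radial and $\inf_PE(P)=E$. Also $E(P)-|P|^2/2m$ is concave, as an infimum of affine functions. In particular $E(P)$ is continuous, and $E(P)-E(0)\le|P|^2/2m$.

For $n\in\mathbb N$ define $G_n(re^{i\theta})=re^{in\theta}$. (This map is used for a different purpose in [F1].) From $1-\cos n\theta\le n^2(1-\cos\theta)$ we get
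$$|G_n(z)-G_n(z')|^2+(n^2-1)(|z|-|z'|)^2\le n^2|z-z'|^2. \tag{8.1}$$

The maps $\Phi\mapsto G_n(\Phi)$ and $\Phi\mapsto|\Phi|$ are continuous on $L^2$. They act pointwise and are positively homogeneous, so they commute with $e^{-itP_{f,j}}$ and $e^{-iteA_j(0)}$. By Trotter's formula they commute with $\mathcal U_j(t)=e^{-it(P_{f,j}+eA_j(0))}$.

Apply (8.1) with $z=e^{itP_j}\mathcal U_j(t)\Phi$ and $z'=\Phi$. Here
$$G_n(z)=e^{itnP_j}\mathcal U_j(t)G_n(\Phi),\qquad|z|=\mathcal U_j(t)|\Phi| .$$
Integrate, divide by $t^2$, and let $t\to0$. This treats the kinetic terms. For the field energy, apply (8.1) inside
$$\langle\Phi,H_f\Phi\rangle=\lim_{t\to0}\frac1{2t}\,\mathbb E|\Phi(\Pi_t)-\Phi(\Pi_0)|^2,$$
where $\Pi_t$ is the stationary Markov process of $H_f$. Adding the results gives
$$q_{nP}(G_n(\Phi))+(n^2-1)q_0(|\Phi|)\le n^2q_P(\Phi).$$
All three vectors have the same norm. Therefore
$$E(nP)-E(0)\le n^2\big(E(P)-E(0)\big). \tag{8.2}$$

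Letting $n\to\infty$ recovers the known fact $E(0)=E$. Next fix $P'\ne0$, and let $P\to0$ with $n=\lceil|P'|/|P|\rceil$. By (8.2) and continuity,
$$\liminf_{P\to0}\frac{E(P)-E}{|P|^2}\ge\frac{E(P')-E}{|P'|^2}.$$
So the limit exists and equals the supremum, which is at most $1/2m$. (For the Fröhlich polaron, the resulting bound $E(P)-E\le|P|^2/2m_{\rm eff}$ was proved by Polzer [Po] with a different method.)

It remains to bound $E(P)$ from below. We have $|\langle P_f\rangle|\le\langle H_f\rangle$. Since $\|\omega^{-1}\mathsf P\delta_0\mathbf e_1\|^2=\Lambda/3\pi^2$, we also have $|\langle A(0)\rangle|^2\le\frac{2\Lambda}{3\pi^2}\langle H_f\rangle$. Write
$$P=\langle P-P_f-eA(0)\rangle+e\langle A(0)\rangle+\langle P_f\rangle$$
in approximate minimizers of $q_P$. The Cauchy–Schwarz inequality gives
$$|P|\le\sqrt{2m_*E(P)}+E(P).$$
For $E'>E$, choose $|P|=2\sqrt{m_*E'}+2E'$. Then $E(P)\ge2E'$, so $E(P)-E\ge E'$, and
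$$m_{\rm eff}\le\frac{|P|^2}{2E'}=2\big(\sqrt{E'}+\sqrt{m_*}\big)^2 .$$
Let $E'\downarrow E$. ∎
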